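\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\cP{\mathcal P}
\def\cF{\mathcal F}
\def\cD{\mathcal D}
\def\cW{\mathcal W}
\def\MI{\operatorname{MI}}
\def\ii{\mathrm i}
\def\eps{\varepsilon}

\begin{document}
\title[$L^q$-spectrum of planar self-affine measures]{The $L^q$-spectrum and the multifractal formalism for planar self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Falconer's formula for the $L^q$-spectrum, for every $q>1$, for strongly separated planar self-affine measures that are dominated or have affinity dimension at most one. We assume a non-resonance condition, which holds for all translations when the matrices freely generate a discrete or algebraic free group. Using dominated subsystems, we deduce a multifractal formalism. We also show that every line meets the self-affine set in dimension at most Marstrand's bound.
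\end{abstract}
\maketitle

\section{Introduction}

Let $\mu$ be a compactly supported Borel probability measure on $\R$ or $\R^2$. The mass of small balls may decay at different rates at different points. The points with rate $\alpha$ form the \emph{level set}
\[
E(\alpha)=\Big\{x\in\operatorname{supp}\mu:\ \lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=\alpha\Big\}.
\]
For $q\ge0$ put $S_q(\mu,r)=\sum_Q\mu(Q)^q$, where $Q$ runs over the cells of positive measure in the grid of mesh $r$. The \emph{$L^q$-spectrum} is
\[
\tau_\mu(q)=\lim_{r\to0}\frac{\log S_q(\mu,r)}{\log r},
\]
provided that the limit exists. The \emph{multifractal formalism} asserts that $\dim_HE(\alpha)$ is the Legendre transform of $\tau_\mu$. This is classical for separated self-similar measures \cite{CM}. For exponentially separated self-similar measures on the line, $\tau_\mu(q)$ was found for all $q>1$ by Shmerkin \cite{Sh}. The corresponding bound for all slices, conjectured by Furstenberg, is due to Shmerkin \cite{Sh} and Wu \cite{Wu}.

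Now let $\Lambda=\{1,\dots,k\}$ with $k\ge2$, and let $\Phi=\{f_i(x)=A_ix+a_i\}_{i\in\Lambda}$, where $A_i\in GL(2,\R)$ and $\|A_i\|<1$. The \emph{self-affine set} $X$ is the non-empty compact set with $X=\bigcup_if_i(X)$. We call $\Phi$ \emph{strongly separated} if this union is disjoint. A positive probability vector $(p_i)$ defines the \emph{self-affine measure} $\mu=\sum_ip_if_i\mu$. After a similarity, we may assume that $f_1(0)=0$ and that $f_i(B)\subset B$ for all $i$, where $B$ is the closed unit disc. For a word $I=i_1\cdots i_n$ write
\[
f_I=f_{i_1}\circ\dots\circ f_{i_n},\qquad A_I=A_{i_1}\cdots A_{i_n},\qquad p_I=p_{i_1}\cdots p_{i_n}.
\]

Let $\sigma_1\ge\sigma_2$ denote the singular values. The \emph{singular value function} is $\varphi^s=\sigma_1^s$ for $0\le s\le1$, and $\varphi^s=\sigma_1\sigma_2^{s-1}$ for $1\le s\le2$. The \emph{affinity dimension} \cite{Fa88} and, for $q>1$, \emph{Falconer's exponent} \cite{Fa99} are
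\[
s_0=\inf\Big\{s:\sum_I\varphi^s(A_I)<\infty\Big\},\qquad
d_q=\sup\Big\{s:\sum_Ip_I^q\,\varphi^s(A_I)^{1-q}<\infty\Big\}.
\]
The sums run over all finite words. Under strong separation, $d_q\le s_0<2$. The tuple $(A_i)$ is \emph{dominated} if $\sigma_2(A_I)/\sigma_1(A_I)$ decays exponentially in $|I|$, uniformly in $I$. It is \emph{typical} if it preserves no finite union of lines and some $A_I$ has eigenvalues of different moduli.

Falconer \cite{Fa99} proved that $\tau_\mu(q)=(q-1)d_q$ for $1<q\le2$ and almost all translations, when $\|A_i\|<1/2$. He raised the problems of going beyond this range of $q$ and of describing the level sets. The formula holds for all $q>1$ if every cylinder is given an independent random perturbation \cite{Fa10}. Barral and Feng \cite{BF} obtained further values of $q$, and part of the formalism, for almost all translations.

Less is known for a given system. Carpets are treated in \cite{FW,Fr}, and Batsis, K\"aenm\"aki and Kempton \cite{BaKK} have partial results for dominated planar systems. B\'ar\'any, Hochman and Rapaport \cite{BHR} computed $\dim_HX$ and $\dim_H\mu$ for typical strongly separated systems. See \cite{HR,Ra,LPZ} for overlaps and higher dimensions, and \cite{BKK} for projections. These theorems describe $\mu$-typical points. For $q>1$, however, $S_q(\mu,r)$ is governed by an exponentially small part of $\mu$, and so it is sensitive to exceptional lines that meet many cylinders.

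Such lines can exist. If two of the maps preserve a common line, then that line meets $X$ in positive dimension, however small $s_0$ is. See \cite{BKY} for the effect on slices and on the Assouad dimension. We exclude this behaviour as follows.

\begin{defn}\label{def:nr}
The system $\Phi$ is \emph{non-resonant} if there is $C>0$ such that
\[
\#\big\{I\in\Lambda^n:\ f_I(\Gamma)\text{ lies within distance }2^{-Cn}\text{ of }\ell\big\}\le2^{o(n)},
\]
uniformly over all lines $\ell$ and all unit segments $\Gamma\subset2B$.
\end{defn}

By Proposition \ref{prop:free}, this holds \emph{for all translations} if the $A_i$ freely generate a free subgroup of $PGL(2,\R)$, and either this subgroup is discrete or the $A_i$ have algebraic entries. These tuples are typical. They form a dense set with non-empty interior.

\begin{thmA}
Let $\Phi$ be strongly separated and non-resonant. Suppose that $(A_i)$ is dominated or that $s_0\le1$. Then
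\[
\tau_\mu(q)=(q-1)d_q\qquad\text{for every }q>1.
\]
\end{thmA}

To describe the level sets, define for $q,\alpha\in\R$
\[
\tau(q)=\sup\Big\{t:\sum_Ip_I^q\|A_I\|^{-t}<\infty\Big\},\qquad \tau^*(\alpha)=\inf_{q\in\R}\{q\alpha-\tau(q)\}.
\]
The function $\tau$ is concave, and $\tau(q)=(q-1)d_q$ when $q>1$ and $d_q<1$.

\begin{thmB}
Let $\Phi$ be strongly separated and non-resonant, and let $(A_i)$ be typical.
\begin{enumerate}
\item[(i)] If $s_0\le1$, then $\tau_\mu=\tau$ on $[0,\infty)$, and $\dim_HE(\alpha)=\tau^*(\alpha)$ for all $\alpha\in[\tau'(+\infty),\tau'(0^+)]$.
\item[(ii)] If $(A_i)$ is dominated, $q>1$ and $d_q<1$, then $\dim_HE(\alpha)=\tau^*(\alpha)$ for all $\alpha\in[\tau'(q^+),\tau'(q^-)]$.
\end{enumerate}
\end{thmB}

The last theorem needs neither domination nor a bound on $s_0$. We write $\dim_A$ for the Assouad dimension.

\begin{thmC}
Let $\Phi$ be strongly separated and non-resonant, and put $t_0=\max\{0,s_0-1\}$. For every $\eps>0$ there is $C_\eps$ such that, for every line $\ell$ and every $0<r<1$, the set $X\cap\ell$ can be covered by $C_\eps r^{-t_0-\eps}$ intervals of length $r$. Moreover, $\dim_AX\le\max\{1,s_0\}$. In particular, if $(A_i)$ is typical and $s_0\ge1$, then $\dim_AX=\dim_HX=s_0$.
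\end{thmC}

We do not settle Falconer's formula for non-dominated tuples with $s_0>1$, and we do not consider $q<0$.

The plan of the proof of Theorem B comes from Mohammadpour's work \cite{Moh} on the entropy spectrum of Lyapunov exponents. Words of bounded length are attached to both ends of every word so as to obtain dominated subsystems. These subsystems recover the pressure even when the norm has a negative exponent. The planar construction appears in \cite{BJKR}, a further application is in \cite{BM}, and the underlying idea goes back to \cite{AMS}.

To pass from words to balls we need a bound on the number of cylinders along an arbitrary line. It comes from Theorem \ref{thm:erg}, which concerns all ergodic measures of the projective cocycle. We use Hochman's inverse theorem \cite{Ho} in the manner of \cite{BHR}, but without the independence on which that paper relies. For self-similar systems, Jordan and Rapaport \cite{JR} deduced a theorem on ergodic measures from an $L^q$ theorem. We argue in the opposite direction.

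Section 2 contains the preliminaries. In Section 3 we compute the entropy along lines, and in Section 4 we turn this into upper bounds. Section 5 constructs the dominated subsystems. Theorems A, B and C are proved in Section 6.

\section{Preliminaries}

\subsection{Standing notation}
Logarithms are to base $2$. The notation $\lesssim$, $\asymp$, $O(\cdot)$ hides constants that depend only on the data fixed at that point. From Section 3 on, $\Phi$ is strongly separated and non-resonant.

Let $\Pi:\Lambda^{\mathbb N}\to X$ be the coding map, and let $I^-$ be the word $I$ without its last letter. Put
\[
\cW_r=\{I:\|A_I\|\le r<\|A_{I^-}\|\}.
\]
Under strong separation, if neither of $I,I'$ is a prefix of the other and $K$ is their longest common prefix, then
\begin{equation}\label{eq:sep}
\operatorname{dist}(f_I(X),f_{I'}(X))\gtrsim\sigma_2(A_K).
\end{equation}
A small closed neighbourhood of $X$ has disjoint images inside its own interior. Hence $\sum_i|\det A_i|<1$ and $s_0<2$. H\"older's inequality applied to $\sum_{I\in\Lambda^n}p_I=1$ gives $d_q\le s_0$.

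For a unit vector $v\in S^1$ let $\pi_v(x)=\langle v,x\rangle$, and set
\[
w_I(v)=|A_I^{T}v|,\qquad l_I(v)=\frac{|\det A_I|}{w_I(v)},\qquad v\cdot I=\frac{A_I^Tv}{w_I(v)}.
\]
The ellipse $f_I(B)$ has width $2w_I(v)$ in the direction $v$, and its longest chord orthogonal to $v$ has length $2l_I(v)$. Both $w_I(v)$ and $l_I(v)$ lie in $[\sigma_2(A_I),\sigma_1(A_I)]$. They are cocycles: $w_{IJ}(v)=w_I(v)w_J(v\cdot I)$, and likewise for $l$.

If $(A_i)$ is dominated, then the transposes have a strictly invariant multicone \cite[Theorem B]{BG}. This gives a non-empty closed set $\mathcal C\subset S^1$ with
\begin{equation}\label{eq:cone}
v\cdot I\in\mathcal C\quad\text{and}\quad w_I(v)\asymp\|A_I\|\qquad\text{for all }v\in\mathcal C\text{ and all }I;
\end{equation}
see \cite[Lemma 2.2]{BoM}.

\subsection{Non-resonant systems}
The commutator argument below is that of Bourgain and Gamburd \cite{BoG}.

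\begin{prop}\label{prop:free}
Suppose that the classes of $A_1,\dots,A_k$ freely generate a free subgroup $F$ of $PGL(2,\R)$. If $F$ is discrete, or if the $A_i$ have algebraic entries, then $\Phi$ is non-resonant.
\end{prop}

\begin{proof}
Let $u$ be the unit direction of $\Gamma$ and let $v$ be a unit normal to $\ell$. Every word $I$ counted in Definition \ref{def:nr} satisfies $|\langle v,A_Iu\rangle|\le2^{1-Cn}$. Fix one such word $I_0$, and let $S$ be the set of all the matrices $A_IA_{I_0}^{-1}$.

These matrices and their inverses have norm $2^{O(n)}$. In the basis $(v^\perp,v)$ they are within $2^{-Cn+O(n)}$ of upper triangular matrices, with implied constants independent of $C$. Hence, for $g_1,\dots,g_4\in S$, the double commutator $[[g_1,g_2],[g_3,g_4]]$ is within $2^{-Cn+O(n)}$ of the identity. It is a word of length at most $32n$ in the $A_i^{\pm1}$. For large $C$ and $n$ it is therefore trivial in $F$, by discreteness in the first case and by Liouville's inequality in the second.

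View $S$ as a set of elements of length at most $2n$ in $F$. Distinct words $I$ give distinct elements. Non-trivial elements of $F$ have cyclic centralizers, and a cyclic subgroup has at most $2R+1$ elements of length at most $R$. If the elements of $S$ commute, then $\#S\le4n+1$. Otherwise choose $g,g'\in S$ with $[g,g']\ne1$. For $s\in S$, the element $[g,s]$ commutes with $[g,g']$, so it takes at most $16n+1$ values. Its value determines $s$ up to the centralizer of $g$. Thus $\#S\le(16n+1)(8n+1)$.
\end{proof}

A tuple that is not typical generates a virtually solvable group, so the tuples in Proposition \ref{prop:free} are typical. Schottky tuples form an open set of examples. Rational examples are dense, because Schottky tuples over $\mathbb Q_2$ form a non-empty open set and $\mathbb Q$ is dense in $\R\times\mathbb Q_2$. Contracting multiples of $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ give examples that are not dominated.

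\subsection{Entropy}
For a random vector $\xi$, put $[\xi]_t=\lfloor2^{\lfloor t\rfloor}\xi\rfloor$, coordinatewise. We write $H$ for entropy and $\MI$ for mutual information. If $\xi$ is discrete, then $\ii(\xi\mid\mathcal A)$ is minus the logarithm of the conditional probability of the observed value of $\xi$. Its mean is $H(\xi\mid\mathcal A)$. We use three standard facts.
\begin{enumerate}
\item[(E1)] If $\mathcal A\subset\mathcal A'$, then $\E\big(\ii(\xi\mid\mathcal A')-\ii(\xi\mid\mathcal A)\big)^+\le2$. Indeed, the ratio of the two conditional probabilities has mean at most $1$.
\item[(E2)] Suppose that $(i_n,\xi_n)\to(i,\xi)$ in law, where $i_n\in\Lambda$ and the $\xi_n$ take values in a compact metric space. Then $\limsup H(i_n\mid\xi_n)\le H(i\mid\xi)$. This follows by using finite partitions with null boundaries.
\item[(E3)] Suppose that $\xi$ takes $2^{O(n)}$ values and that, with probability tending to $1$, it lies in a set of size $2^{o(n)}$ that depends only on $\zeta$. Then $H(\xi\mid\zeta)=o(n)$.
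\end{enumerate}
When $H(\xi\mid\zeta)=o(n)$, we say that $\zeta$ \emph{essentially determines} $\xi$. This relation is transitive.

Let $\cD_N$ be the partition of $\R$ into dyadic intervals of length $2^{-N}$. The following is Hochman's inverse theorem, averaged over components.

\begin{thm}[{\cite[Theorem 2.7]{Ho}}]\label{thm:hoch}
For every $\eps>0$ and all large $L$ there is $\delta>0$ such that the following holds for all large $N$. Let $\theta,\zeta$ be probability measures on $[0,1)$ with
\[
H(\theta*\zeta,\cD_N)<H(\zeta,\cD_N)+\delta N.
\]
Then, for all but $\eps N$ of the levels $0\le j<N$, either $H(\zeta,\cD_{j+L}\mid\cD_j)\ge(1-\eps)L$ or $H(\theta,\cD_{j+L}\mid\cD_j)\le\eps L$.
\end{thm}

We need a version for variables that are only nearly independent.

\begin{lem}\label{lem:inv}
Let $0\le\gamma<1$. For each $n$, let $U,W$ be bounded real random variables, let $\cF$ be a $\sigma$-algebra, and let $a<b$ be integers with $b-a\asymp n$. Suppose that
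\begin{enumerate}
\item[(i)] $\MI([U]_b;[W]_b\mid\cF)=o(n)$;
\item[(ii)] $\displaystyle\lim_{L\to\infty}\limsup_{n\to\infty}\frac1n\sum_{j=a}^{b-L}\E\Big|\frac1L\,\ii([W]_{j+L}\mid[W]_j,\cF)-\gamma\Big|=0$;
\item[(iii)] $H([U+W]_b\mid[U+W]_a,\cF)\le H([W]_b\mid[W]_a,\cF)+o(n)$.
\end{enumerate}
Then $H([U]_b\mid[U]_a,\cF)=o(n)$.
\end{lem}

\begin{proof}
Suppose that the last entropy is at least $3c(b-a)$ along a subsequence, where $c>0$. Put $\eps=\min\{c/5,(1-\gamma)/2\}$. We choose $L$ large, then $\delta$ from Theorem \ref{thm:hoch}, then $N$ large, and finally we let $n\to\infty$. After discarding fewer than $N$ levels, we may assume that $N$ divides $b-a$.

Pick $e$ uniformly from $\{a,a+N,\dots,b-N\}$, independently of everything else. Let $\theta$ be the law of $2^eU-[U]_e$ given $(\cF,[U]_e)$. Let $\zeta$ be the law of $2^eW-[W]_e$ given $(\cF,[W]_e)$. Since $\E H(\theta,\cD_N)\ge2cN$, we have $H(\theta,\cD_N)\ge cN$ with probability at least $c$. On this event,
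\[
\sum_{j<N}H(\theta,\cD_{j+L}\mid\cD_j)\ge L(cN-L),
\]
so at least $(c-\eps)N-L$ of these terms exceed $\eps L$. If in addition $H(\theta*\zeta,\cD_N)<H(\zeta,\cD_N)+\delta N$, then Theorem \ref{thm:hoch} gives at least $cN/2$ levels $j$ with
\[
H(\zeta,\cD_{j+L}\mid\cD_j)\ge\Big(\gamma+\frac{1-\gamma}2\Big)L .
\]
The left side is a conditional expectation of $\ii([W]_{e+j+L}\mid[W]_{e+j},\cF)$. By (ii) and Markov's inequality, the existence of so many such levels has probability less than $c/2$. This holds for $L$ large, independently of $N$, once $n$ is large. We always have $H(\theta*\zeta,\cD_N)\ge H(\zeta,\cD_N)-O(1)$. Therefore
\begin{equation}\label{eq:gain}
\E H(\theta*\zeta,\cD_N)\ge\E H(\zeta,\cD_N)+c\delta N/2-O(1).
\end{equation}

Consider the joint law of the next $N$ digits of $U$ and $W$, given $(\cF,[U]_e,[W]_e)$. By the chain rule, its mean relative entropy with respect to the level-$N$ discretization of $\theta\times\zeta$ is at most
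\[
\frac N{b-a}\MI([U]_b;[W]_b\mid\cF)=o(1).
\]
By Pinsker's inequality, the two laws are $o(1)$ apart in total variation, on average. They live on a fixed finite set, on which entropy is uniformly continuous. Hence
\begin{align*}
H([U+W]_b\mid[U+W]_a,\cF)&\ge\sum_e\Big(H([U+W]_{e+N}\mid[U]_e,[W]_e,\cF)-O(1)\Big)\\
&\ge\frac{b-a}N\Big(\E H(\theta*\zeta,\cD_N)-O(1)\Big)-o(n),
\end{align*}
where the constants $O(1)$ are absolute. Since $\frac{b-a}N\E H(\zeta,\cD_N)=H([W]_b\mid[W]_a,\cF)$, inequality \eqref{eq:gain} contradicts (iii) for large $N$.
\end{proof}

\section{Entropy along lines}

Let $T$ be the homeomorphism of $S^1\times\Lambda^{\mathbb Z}$ given by
\[
T(v,\omega)=\big(v\cdot\omega_1,(\omega_{j+1})_{j\in\mathbb Z}\big).
\]
Write $\omega_i^j=\omega_i\cdots\omega_j$. Define
\[
v_0=v,\qquad x_0=\Pi(\omega_1\omega_2\cdots),\qquad y_0=\langle v_0,x_0\rangle,\qquad \ell_0=(v_0,y_0),
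\]
and let $v_j,x_j,y_j,\ell_j$ be their compositions with $T^j$. We identify a pair $(v,y)$ with the line $\{\pi_v=y\}$. Put $G_j=A_{\omega_1^j}^Tv_0$ and $U_j=\langle v_0,f_{\omega_1^j}(0)\rangle$. Then
\begin{equation}\label{eq:y}
y_0=U_j+\langle G_j,x_j\rangle=U_j+|G_j|\,y_j,\qquad f_{\omega_1^j}(\ell_j)=\ell_0.
\end{equation}
Let $\cP_j$ be the $\sigma$-algebra generated by $v_j$ and $(\omega_i)_{i\le j}$. For $j\ge0$ we have
\begin{equation}\label{eq:past}
\cP_j=\cP_0\vee\omega_1^j,\qquad \cP_j\vee y_j=\cP_0\vee y_0\vee\omega_1^j.
\end{equation}
For a $T$-invariant probability measure $m$, set
\begin{gather*}
h=H(\omega_1\mid\cP_0),\qquad \eta=H(\omega_1\mid\cP_0,y_0),\\
\lambda=-\E\log w_{\omega_1}(v),\qquad\lambda'=-\E\log l_{\omega_1}(v).
\end{gather*}
Both $\lambda$ and $\lambda'$ are positive. The quantity $\eta$ is the entropy that remains once the line is known. The difference $h-\eta$ is a version of the projection entropy of Feng and Hu \cite{FH}.

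\begin{thm}\label{thm:erg}
If $m$ is ergodic, then $\eta=\max\{0,h-\lambda\}$.
\end{thm}

For the rest of this section $m$ is ergodic, and
\[
\gamma=(h-\eta)/\lambda,\qquad \Delta=\max\{0,\lambda-\lambda'\}<\lambda .
\]
We write ``whp'' for ``with probability tending to $1$ as $n\to\infty$''. By the ergodic theorem, whp we have
\begin{equation}\label{eq:birk}
w_{\omega_{i+1}^j}(v_i)=2^{-(j-i)\lambda+o(n)},\qquad \|A_{\omega_{i+1}^j}\|\le2^{-(j-i)(\lambda-\Delta)+o(n)}
\end{equation}
for all $0\le i\le j\le O(n)$. To see the second estimate, note that in the frames $(v_j,v_j^\perp)$ the matrices $A^T_{\omega_{j+1}}$ are triangular. Their diagonal entries are $w_{\omega_{j+1}}(v_j)$ and $\pm l_{\omega_{j+1}}(v_j)$, and the third entry is bounded. Also $\lambda-\Delta=\min\{\lambda,\lambda'\}$.

By \eqref{eq:past}, the chain rule and the ergodic theorem,
\begin{equation}\label{eq:smb}
\tfrac1n\,\ii(\omega_1^n\mid\cP_0)\to h,\qquad \tfrac1n\,\ii(\omega_1^n\mid\cP_0,y_0)\to\eta\qquad\text{in }L^1.
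\end{equation}
The means of these two variables are exactly $h$ and $\eta$.

\begin{lem}\label{lem:dim}
We have $\frac1t\,\ii([y_0]_t\mid\cP_0)\to\gamma$ in $L^1$ as $t\to\infty$. In particular, $\gamma\le1$.
\end{lem}

\begin{proof}
It suffices to take $t=n\lambda$. Put $Y=[y_0]_{n\lambda}$. Let $\eps>0$ and $j\le(1-\eps)n$. By \eqref{eq:y} and \eqref{eq:birk}, the pair $(\cP_j,Y)$ determines $y_j$ up to an error that tends to $0$ in probability, uniformly in $j$. By (E2) and stationarity, $H(\omega_{j+1}\mid\cP_j,Y)\le\eta+o(1)$. Summing over $j$ and letting $\eps\to0$, we obtain
\[
H(\omega_1^n\mid\cP_0,Y)\le n\eta+o(n).
\]
Together with (E1) and \eqref{eq:smb}, this gives $\frac1n\ii(\omega_1^n\mid\cP_0,Y)\to\eta$ in $L^1$. Now use
\[
\ii(Y\mid\cP_0)=\ii(\omega_1^n\mid\cP_0)+\ii(Y\mid\cP_n)-\ii(\omega_1^n\mid\cP_0,Y).
\]
The middle term has mean $o(n)$ by (E3), since $|y_0-U_n|\le|G_n|$.
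\end{proof}

The next lemma says that the past tells us little about the future, once the direction is known to a suitable precision.

\begin{lem}\label{lem:indep}
If $\Delta'>\Delta$, then $H(\omega_1^n\mid[v_0]_{\Delta'n})\le nh+o(n)$.
\end{lem}

\begin{proof}
Let $\tilde v$ be a unit vector determined by $[v_0]_{\Delta'n}$, with $|\tilde v-v_0|\lesssim2^{-\Delta'n}$. By \eqref{eq:birk}, whp $|A^T_{\omega_1^j}(\tilde v-v_0)|=o(|G_j|)$ for all $j\le n$. So $\tilde v\cdot\omega_1^j-v_j\to0$ in probability, uniformly in $j\le n$. By (E2) and stationarity,
\[
H(\omega_{j+1}\mid\omega_1^j,[v_0]_{\Delta'n})\le h+o(1)
\]
uniformly for $\sqrt n\le j<n$. Sum over $j$.
\end{proof}

\begin{lem}\label{lem:key}
Suppose that $\gamma<1$. Let $t,M\asymp n$ be integers, and put $a=\lfloor t\lambda\rfloor$ and $b=\lfloor(t+M)\lambda\rfloor$. Then
\[
H([U_t]_b\mid[U_t]_a,[G_t]_b,\cP_0)=o(n).
\]
\end{lem}

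\begin{proof}
We apply Lemma \ref{lem:inv} with
\[
\cF=\cP_0\vee[G_t]_b\subset\cP_t,\qquad U=U_t,\qquad W=\langle2^{-b}[G_t]_b,x_t\rangle.
\]
By \eqref{eq:y},
\begin{equation}\label{eq:W}
W=y_0-U_t+O(2^{-b})=|G_t|\,y_t+O(2^{-b}).
\end{equation}

\emph{Condition (i).} Let $J=\omega_{t+1}^{t+M}$. By \eqref{eq:birk}, $\cF$ essentially determines $[v_t]_{M\lambda}$. Since $\lambda>\Delta$, Lemma \ref{lem:indep} gives $H(J\mid\cF)\le Mh+o(n)$. On the other hand, $H(J\mid\cP_t)=Mh$. Moreover, $(\cF,J)$ essentially determines $[W]_b$, because
\[
\big|W-\langle2^{-b}[G_t]_b,f_J(0)\rangle\big|\le|G_{t+M}|+O(2^{-b}).
\]
Hence $\MI(\cP_t;[W]_b\mid\cF)=o(n)$. This gives (i), as $U$ is $\cP_t$-measurable.

\emph{Condition (iii).} By \eqref{eq:W} and \eqref{eq:birk}, the variables $[W]_b$ and $[y_t]_{b-a}$ essentially determine each other given $\cP_t$, and $H([W]_a)=o(n)$. The previous step and Lemma \ref{lem:dim} now give
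\begin{equation}\label{eq:HW}
H([W]_b\mid[W]_a,\cF)=\gamma(b-a)+o(n).
\end{equation}
By \eqref{eq:W} and Lemma \ref{lem:dim} again,
\[
H([U+W]_b\mid[U+W]_a,\cF)\le H([y_0]_b\mid[y_0]_a,\cP_0)+O(1)=\gamma(b-a)+o(n).
\]

\emph{Condition (ii).} Fix $L$. For $a\le j\le b-L$, put $\xi_j=\ii([W]_{j+L}\mid[W]_j,\cF)$. By \eqref{eq:HW} and telescoping, $\sum_j\E(\xi_j-\gamma L)=o(n)$. It is therefore enough to bound $\sum_j\E(\gamma L-\xi_j)^+$.

Let $\rho_j$ be the first time $i\ge0$ with $|G_i|\le2^{-j}$. This is a stopping time for $(\cP_i)$, and $\sum_j\PP(\rho_j<t)=o(n)$ by \eqref{eq:birk}. On the event $\{\rho_j=i\}$ with $i\ge t$, we have
\[
W=U_i-U_t+|G_i|\,y_i+O(2^{-b}),\qquad |G_i|\asymp2^{-j}.
\]
On this event and given $\cP_i$, the variable $[W]_j$ takes $O(1)$ values, while $[W]_{j+L}$ and $[y_i]_L$ determine each other up to $O(1)$ choices. Apply (E1) to pass from $\cF$ to the $\sigma$-algebra at the stopping time $\max\{\rho_j,t\}$. We get
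\[
\E(\gamma L-\xi_j)^+\le\sum_{i}\E\Big[1_{\{\rho_j=i\}}\big|\ii([y_i]_L\mid\cP_i)-\gamma L\big|\Big]+L\,\PP(\rho_j<t)+O(1).
\]
All the $\rho_j$ are $O(n)$, and each $i$ equals $\rho_j$ for only $O(1)$ values of $j$. By stationarity,
\[
\sum_j\E(\gamma L-\xi_j)^+\le O(n)\Big(\E\big|\ii([y_0]_L\mid\cP_0)-\gamma L\big|+1\Big)+o(n),
\]
where the constant in $O(n)$ does not depend on $L$. Now (ii) follows from Lemma \ref{lem:dim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
We know that $\eta\ge0$ and, by Lemma \ref{lem:dim}, that $\eta\ge h-\lambda$. Suppose for a contradiction that $\eta>0$ and $\gamma<1$. Put $I=\omega_1^n$ and
\[
\Psi_n(t)=H([\ell_n]_t\mid\cP_0,y_0),\qquad\psi(z)=\limsup_{n\to\infty}\frac1n\Psi_n(zn).
\]
We will show that $\psi$ vanishes identically. Fix $z>0$ and an integer $k'\ge1$. Define
\begin{gather*}
M=\lfloor zn/(k'\lambda)\rfloor,\qquad N=k'M,\qquad u=M\lambda,\\
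J=\omega_{n+1}^{n+N},\qquad Y=[y_0]_{(n+N)\lambda},\\
\mathcal A=\cP_0\vee[U_n]_{n\lambda}\vee[G_n]_{n\lambda+u}\vee[v_n]_{N\Delta+u}\subset\cP_n .
\end{gather*}

\emph{Step 1: $(\mathcal A,J)$ essentially determines $Y$.} Let $t=n+jM$ with $0\le j<k'$. We have $G_t=|G_n|\,A^T_{\omega_{n+1}^t}v_n$. Replace $|G_n|$ and $v_n$ by the approximations that $\mathcal A$ provides. By \eqref{eq:birk}, whp the resulting error is at most
\[
2^{-n\lambda-u-jM\lambda+o(n)}+2^{-n\lambda-N\Delta-u-jM(\lambda-\Delta)+o(n)}\le2^{-t\lambda-u+o(n)}.
\]
So $(\mathcal A,J)$ essentially determines $[G_t]_{t\lambda+u}$. Suppose that it also essentially determines $[U_t]_{t\lambda}$, as it does for $j=0$. By Lemma \ref{lem:key}, it then essentially determines $[U_t]_{t\lambda+u}$. Since
\[
U_{t+M}=U_t+\langle G_t,f_{\omega_{t+1}^{t+M}}(0)\rangle,
\]
it essentially determines $[U_{t+M}]_{(t+M)\lambda}$. After $k'$ steps we reach $[U_{n+N}]_{(n+N)\lambda}$, which essentially determines $Y$.

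\emph{Step 2: $I$ and $J$ are nearly independent given $(Y,\mathcal A)$.} By Lemma \ref{lem:indep}, $\MI(I;J\mid\mathcal A)=H(J\mid\mathcal A)-Nh=o(n)$. With Step 1,
\[
\MI(I;J\mid Y,\mathcal A)\le\MI(I;J\mid\mathcal A)+H(Y\mid J,\mathcal A)=o(n).
\]
Let $J'$ be a conditionally independent copy of $J$, given $\cP_n\vee Y=I\vee Y\vee\mathcal A$. Then
\begin{equation}\label{eq:two}
\MI(I;(J,J')\mid Y,\mathcal A)\le2\MI(I;J\mid Y,\mathcal A)=o(n).
\end{equation}

\emph{Step 3: two futures determine the line.} By \eqref{eq:y} and \eqref{eq:birk}, the pair $(\cP_n,Y)$ determines a line $\tilde\ell=(v_n,\tilde y)$ such that $|\tilde y|\le1$ and, whp, $|\tilde y-y_n|\le2^{-N\lambda+o(n)}$. The point $f_J(0)$ is within $w_J(v_n)$ of $\ell_n$. So whp it is within $2^{-N\lambda+o(n)}$ of $\tilde\ell$. The same is true of $f_{J'}(0)$, since $(\tilde\ell,J')$ has the law of $(\tilde\ell,J)$.

Put $R=\lfloor\sqrt n\rfloor$. The probability that $J$ and $J'$ have the same first $R$ letters is
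\begin{align*}
\E\sum_{K\in\Lambda^R}\PP(\omega_{n+1}^{n+R}=K\mid\cP_n,Y)^2&\le\E\sum_{K\in\Lambda^R}\PP(\omega_{n+1}^{n+R}=K\mid\cP_n,y_n)^2\\
&=\E\,2^{-\ii(\omega_1^R\mid\cP_0,y_0)}.
\end{align*}
This tends to $0$ by \eqref{eq:smb}, because $\eta>0$. Since $0\in X$, estimate \eqref{eq:sep} shows that whp $|f_J(0)-f_{J'}(0)|\ge2^{-o(n)}$. Therefore $(J,J')$ essentially determines $[\tilde\ell]_{N\lambda}$.

As $\tilde\ell$ is a function of $(I,Y,\mathcal A)$, it follows from \eqref{eq:two} that $H([\tilde\ell]_{N\lambda}\mid Y,\mathcal A)=o(n)$. Hence
\begin{equation}\label{eq:line}
H([\ell_n]_{N\lambda}\mid Y,\mathcal A)=o(n).
\end{equation}

\emph{Step 4: conclusion.} Given $(\cP_0,y_0)$, the variable $Y$ is known. The three variables in the definition of $\mathcal A$ have conditional entropy at most $o(n)$, $2u+o(n)$ and $\Psi_n(N\Delta)+2u+O(1)$, respectively. Thus \eqref{eq:line} gives
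\[
\Psi_n(N\lambda)\le\Psi_n(N\Delta)+4u+o(n),
\]
and so $\psi(z)\le\psi(z\Delta/\lambda)+4z/k'$. Let $k'\to\infty$ and iterate. Since $\Delta/\lambda<1$ and $\psi(z)\le3z$, we obtain $\psi\equiv0$.

Let $C$ be as in Definition \ref{def:nr}. The value of $[\ell_n]_{(C+1)n}$ determines a unit segment $\Gamma\subset2B$ that lies within $O(2^{-(C+1)n})$ of $\ell_n$. For large $n$, the segment $f_I(\Gamma)$ then lies within $2^{-Cn}$ of $\ell_0$. By non-resonance, $\ell_0$ and $[\ell_n]_{(C+1)n}$ essentially determine $I$. Therefore
\[
n\eta=H(I\mid\cP_0,y_0)\le\Psi_n((C+1)n)+o(n)=o(n),
\]
which contradicts $\eta>0$.
\end{proof}

\section{Upper bounds}

Backward ergodic averages show that invariant sets are $\cP_0$-measurable, up to null sets. Hence $h$, $\eta$, $\lambda$ and $\lambda'$ are the averages of their values on the ergodic components of $m$. The next lemma is the usual construction from the proof of the variational principle.

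\begin{lem}\label{lem:var}
Fix $K>0$. For each $n$ in an infinite set, let $v\in S^1$, let $I$ be a random word of length $n$, and let $y$ be a real random variable with
\[
|y-\langle v,f_I(0)\rangle|\le Kw_I(v).
\]
Then there are a subsequence and a $T$-invariant measure $m$ such that
\[
\limsup\frac1nH(I)\le h,\qquad\limsup\frac1nH(I\mid y)\le\eta,
\]
and such that the means of $-\frac1n\log w_I(v)$, $-\frac1n\log l_I(v)$ and $-\frac1n\log p_I$ converge to $\lambda$, $\lambda'$ and $\beta:=-\E_m\log p_{\omega_1}$. If all the vectors $v$ lie in the set $\mathcal C$ of \eqref{eq:cone}, then $v_0\in\mathcal C$ almost surely.
\end{lem}

\begin{proof}
Extend $I=\omega_1^n$ on both sides by the letter $1$. Let $m$ be a weak limit of the laws of $T^j(v,\omega)$, where $j$ is uniform in $\{0,\dots,n-1\}$. The measure $m$ is invariant. The statements about the means and about $\mathcal C$ follow from continuity and the cocycle identities.

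Put $\tilde y_j=(y-U_j)/|G_j|$. Then $|\tilde y_j-y_j|\le K(\max_i\|A_i\|)^{n-j}$. By the chain rule,
\[
\frac1nH(I\mid y)=\frac1n\sum_{j<n}H(\omega_{j+1}\mid\omega_1^j,y)\le H\big(\omega_{j+1}\mid v_j,(\omega_{j-i})_{i\ge0},\tilde y_j\big),
\]
where $j$ is random on the right side. By (E2), the upper limit of the right side is at most $\eta$. The bound for $H(I)$ is obtained in the same way, omitting $y$.
\end{proof}

We will also use Gibbs' inequality, conditionally on $\cP_0$. For positive continuous weights $g_I(v)$, it reads
\begin{equation}\label{eq:gibbs}
nh+\E\log g_{\omega_1^n}(v_0)\le\E\log\sum_{I\in\Lambda^n}g_I(v_0).
\end{equation}

\begin{prop}\label{prop:count}
Let $t_0=\max\{0,s_0-1\}$ and $\eps>0$. There is $C_\eps$ such that, for every line $\ell$ with unit normal $v$ and every $0<\rho<1$,
\[
\#\{I:\ f_I(B)\cap\ell\ne\emptyset,\ l_I(v)\ge\rho\}\le C_\eps\rho^{-t_0-\eps}.
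\]
\end{prop}

\begin{proof}
These words have length $O(\log(1/\rho))$. It therefore suffices to show that
\[
Z_n(\ell):=\sum_{I\in\Lambda^n,\ f_I(B)\cap\ell\ne\emptyset}l_I(v)^{t_0}\le2^{o(n)}
\]
uniformly in $\ell$. Suppose instead that $Z_n(\ell)\ge2^{cn}$ for some $c>0$ and infinitely many $n$, with $\ell=(v,y)$ depending on $n$. Choose $I$ at random, with probability proportional to its term in the sum. Then
\[
\log Z_n(\ell)=H(I)+t_0\E\log l_I(v).
\]
Lemma \ref{lem:var}, applied with $y$ constant, gives an invariant measure with $\eta>t_0\lambda'$. Passing to an ergodic component, we may take it to be ergodic.

We have $w_I(v)l_I(v)^{t_0}\le\varphi^{s_0}(A_I)$ and $\sum_{I\in\Lambda^n}\varphi^{s_0}(A_I)\le2^{o(n)}$. So \eqref{eq:gibbs} gives $h\le\lambda+t_0\lambda'$. By Theorem \ref{thm:erg}, $\eta\le t_0\lambda'$, a contradiction.
\end{proof}

\begin{cor}\label{cor:overlap}
Suppose that $s_0\le1$. Then a disc of radius $r$ meets $f_I(B)$ for at most $r^{-o(1)}$ words $I\in\cW_r$, uniformly in the disc. Consequently, for every $q\ge0$,
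\begin{equation}\label{eq:symb}
S_q(\mu,r)=r^{o(1)}\sum_{I\in\cW_r}p_I^q.
\end{equation}
\end{cor}

\begin{proof}
The ellipses in question have diameter comparable to $r$. So each of them meets one of $O(1)$ horizontal or vertical lines that depend only on the disc. Since $l_I(v)\ge r^{O(1)}$ for $I\in\cW_r$, Proposition \ref{prop:count} with $t_0=0$ gives the first claim.

For the second, note that $\mu=\sum_{I\in\cW_r}p_If_I\mu$. Each measure $f_I\mu$ charges $O(1)$ squares of the grid, and each square is charged by $r^{-o(1)}$ of these measures.
\end{proof}

\begin{prop}\label{prop:proj}
Let $(A_i)$ be dominated, let $q>1$, and let $0<s<\min\{1,d_q\}$. Then
\[
S_q(\pi_v\mu,r)\le r^{(q-1)s-o(1)}\qquad\text{as }r\to0,
\]
uniformly for $v\in\mathcal C$.
\end{prop}

\begin{proof}
Let $\mathcal V=\{I:w_I(v)\le r<w_{I^-}(v)\}$. Its words have length comparable to $\log(1/r)$. Put $y(I)=r\lfloor\langle v,f_I(0)\rangle/r\rfloor$. The measure $\pi_vf_I\mu$ is supported within $2r$ of $y(I)$. Hence, for some $n\asymp\log(1/r)$,
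\[
S_q(\pi_v\mu,r)\lesssim(\log(1/r))^qZ,\quad\text{where } Z=\sum_yb_y^q,\quad b_y=\sum_{I\in\mathcal V\cap\Lambda^n,\ y(I)=y}p_I .
\]
Choose $y$ with probability $b_y^q/Z$. Then choose $I$ with $y(I)=y$, with probability $p_I/b_y$. A direct computation gives
\[
\log Z=H(I)+(q-1)H(I\mid y)+q\,\E\log p_I .
\]
Also $w_I(v)\asymp r$. If the proposition fails, Lemma \ref{lem:var} gives an invariant measure with $v_0\in\mathcal C$ almost surely and
\begin{equation}\label{eq:bad}
h+(q-1)\eta-q\beta+(q-1)s\lambda>0.
\end{equation}
Again we may take it to be ergodic.

Apply \eqref{eq:gibbs} with $g_I=p_I^qw_I(v)^{(1-q)s}$. By \eqref{eq:cone}, and since $s<\min\{1,d_q\}$, the sums on the right are bounded. Thus $h-q\beta+(q-1)s\lambda\le0$, and \eqref{eq:bad} forces $\eta>0$. By Theorem \ref{thm:erg}, $\eta=h-\lambda$. The left side of \eqref{eq:bad} is then
\[
q(h-\beta)-(q-1)(1-s)\lambda .
\]
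This is negative, because \eqref{eq:gibbs} with $g_I=p_I$ gives $h\le\beta$. We have reached a contradiction.
\end{proof}

\section{Dominated subsystems}

In this section $(A_i)$ is typical. We first record the construction of \cite{BJKR,Moh}, in a form with uniform constants.

\begin{prop}\label{prop:dom}
There are a set of words $\mathcal G$, closed under concatenation, and constants $c,K>0$ with the following properties.
\begin{enumerate}
\item[(i)] $\|A_{IJ}\|\ge c\|A_I\|\|A_J\|$ for all $I,J\in\mathcal G$.
\item[(ii)] For every word $I$ there are words $J_1,J_2$ of length at most $K$ such that $J_1IJ_2\in\mathcal G$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P=A_{I_0}$ have eigenvalues of different moduli. Let $e$ and $\xi$ be its leading right and left eigenvectors, with $\xi(e)=1$. Work in a basis in which every entry of the projection $e\otimes\xi$ equals $1/2$.

Let $\mathcal G$ consist of the words $I$ for which $A_I$ or $-A_I$ has positive entries, and any two entries in the same row or column have ratio at most $2$. This condition is preserved under products. It makes all four entries comparable, which gives (i).

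For each matrix $D$ of norm one, irreducibility gives words $K_1,K_2$ with $\xi(A_{K_1}DA_{K_2}e)\ne0$. By compactness, finitely many pairs $(K_1,K_2)$ suffice, with a uniform lower bound for the modulus of this number. The normalized powers of $P$ converge to $e\otimes\xi$. So, for a large $N$ independent of $D$, a scalar multiple of $P^NA_{K_1}DA_{K_2}P^N$ is as close to $e\otimes\xi$ as we wish. Taking $D=A_I/\|A_I\|$, $J_1=I_0^NK_1$ and $J_2=K_2I_0^N$, we obtain (ii).
\end{proof}

We next show that these subsystems realize the whole Legendre transform. The concatenation at the end of the proof is a Moran construction; compare \cite{Fe}.

\begin{prop}\label{prop:moran}
The function $\tau^*$ is finite and non-negative on $[\tau'(+\infty),\tau'(-\infty)]$. For each $\alpha$ in this interval there is a probability measure $\nu$ on $\Lambda^{\mathbb N}$ such that
\[
p_I=r^{\alpha+o(1)}\qquad\text{and}\qquad\nu[I]\le r^{\tau^*(\alpha)-o(1)}
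\]
as $r\to0$, uniformly over $I\in\cW_r$ with $\nu[I]>0$.
\end{prop}

\begin{proof}
Call a non-empty set $\mathcal B\subset\mathcal G$ of words of one length an \emph{$(\alpha,g,\eps)$-family of size $R$} if, for all $I\in\mathcal B$,
\[
\big|\log\|A_I\|+R\big|\le\eps R,\qquad|\log p_I+\alpha R|\le\eps R,\qquad\log\#\mathcal B\ge(g-\eps)R.
\]
Let $\mathcal K$ be the set of pairs $(\alpha,g)$ for which such families exist with arbitrarily small $\eps$ and arbitrarily large $R$.

The set $\mathcal K$ is closed. On it, $\alpha$ is bounded and $g$ is bounded above. If it contains $(\alpha,g)$, then it contains $(\alpha,g')$ for all $g'\le\max\{0,g\}$. It is also convex. Indeed, we may concatenate words from two families in any prescribed proportion. By Proposition \ref{prop:dom}(i), each junction changes the logarithm of the norm by $O(1)$, which is negligible for large families.

We claim that
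\begin{equation}\label{eq:leg}
\tau(q)=\min_{(\alpha,g)\in\mathcal K}(q\alpha-g)\qquad\text{for every }q\in\R.
\end{equation}
If $(\alpha,g)\in\mathcal K$ and $t>q\alpha-g$, then the corresponding families already make $\sum_Ip_I^q\|A_I\|^{-t}$ diverge. So $\tau(q)\le q\alpha-g$.

Conversely, let $t>\tau(q)$. For infinitely many $n$, the words of length $n$ contribute at least $n^{-2}$ to the series. Sort them according to $\lfloor\log\|A_I\|\rfloor$, $\lfloor\log p_I\rfloor$ and the pair $(J_1,J_2)$ from Proposition \ref{prop:dom}(ii). There are $O(n^2)$ classes, so one of them contributes $\gtrsim n^{-4}$. Replacing $I$ by $J_1IJ_2$ moves this class into $\mathcal G$, and changes $\log\|A_I\|$ and $\log p_I$ by $O(1)$. Along a subsequence we obtain a pair $(\alpha,g)\in\mathcal K$ with $q\alpha-g\le t$. This proves \eqref{eq:leg}.

By convex duality, $\mathcal K=\{(\alpha,g):g\le\tau^*(\alpha)\}$. This gives the first assertion.

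Finally, choose $(\alpha,\tau^*(\alpha),\eps_j)$-families $\mathcal B_j$ of size $R_j$, with $\eps_j\to0$ and $R_j\to\infty$. Choose integers $N_j\ge jR_{j+1}/R_j$. Let $\nu$ be the law of the concatenation of $N_1$ independent uniform words from $\mathcal B_1$, then $N_2$ from $\mathcal B_2$, and so on.

Let $I$ be a prefix that consists of complete blocks, and let $R$ be the sum of their sizes. By Proposition \ref{prop:dom}(i),
\[
\log\|A_I\|=-R+o(R),\quad\log p_I=-\alpha R+o(R),\quad\log\nu[I]\le-\tau^*(\alpha)R+o(R).
\]
By the choice of the $N_j$, the next block has length $o(R)$. So the same estimates hold for every prefix.
\end{proof}

\section{The proofs of Theorems A, B and C}

\begin{proof}[Proof of Theorem A]
We first bound $S_q(\mu,r)$ from below, by Falconer's argument \cite{Fa99}. Let $d_q<s\le2$, and put $\Theta(I)=p_I^q\varphi^s(A_I)^{1-q}$. There is $N$ with $\sum_{I\in\Lambda^N}\Theta(I)\ge1$, since otherwise the series defining $d_q$ would converge at every exponent below $s$.

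Let $\mathcal V$ be the set of minimal concatenations $I$ of words of length $N$ such that $\sigma_{\lceil s\rceil}(A_I)\le r$. Since $\Theta(IJ)\ge\Theta(I)\Theta(J)$, we have $\sum_{I\in\mathcal V}\Theta(I)\ge1$. For $I\in\mathcal V$, the ellipse $f_I(B)$ meets $O(\varphi^s(A_I)r^{-s})$ squares of the grid. By H\"older's inequality,
\[
S_q(\mu,r)\ge\sum_{I\in\mathcal V}p_I^qS_q(f_I\mu,r)\gtrsim r^{(q-1)s}\sum_{I\in\mathcal V}\Theta(I)\ge r^{(q-1)s}.
\]

It remains to show that $S_q(\mu,r)\le r^{(q-1)s-o(1)}$ for all $s<d_q$ close to $d_q$. If $s_0\le1$, then $s<1$, and $\varphi^s(A_I)\asymp r^s$ on $\cW_r$. The bound then follows from \eqref{eq:symb}.

Suppose that $(A_i)$ is dominated, and fix $v\in\mathcal C$. If $d_q\le1$, use $S_q(\mu,r)\lesssim S_q(\pi_v\mu,r)$ and Proposition \ref{prop:proj}. If $d_q>1$, take $1<s<d_q$ and let
\[
\mathcal V=\{I:\sigma_2(A_I)\le r<\sigma_2(A_{I^-})\}.
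\]
By \eqref{eq:sep}, each square of the grid meets $O(1)$ of the sets $f_I(X)$ with $I\in\mathcal V$. The measure $\pi_vf_I\mu$ is a copy of $\pi_{v\cdot I}\mu$ scaled by $w_I(v)$, and $r\le r/w_I(v)\lesssim1$. Apply Proposition \ref{prop:proj} with exponents tending to $1$, together with \eqref{eq:cone}. This gives
\begin{align*}
S_q(\mu,r)&\lesssim\sum_{I\in\mathcal V}p_I^q\,S_q\big(\pi_{v\cdot I}\mu,\,r/w_I(v)\big)\\
&\le r^{-o(1)}\sum_{I\in\mathcal V}p_I^q\Big(\frac r{\sigma_1(A_I)}\Big)^{q-1}
\lesssim r^{(q-1)s-o(1)}\sum_{I\in\mathcal V}p_I^q\varphi^s(A_I)^{1-q}.
\end{align*}
The last sum is bounded because $s<d_q$.
\end{proof}

\begin{proof}[Proof of Theorem B]
We begin with the spectrum in case (i). For $t<\tau(q)$ we have $\sum_{I\in\cW_r}p_I^q\lesssim r^t$. Choose $\alpha$ with $\tau^*(\alpha)=q\alpha-\tau(q)$. By Proposition \ref{prop:moran}, $\cW_r$ contains at least $r^{-\tau^*(\alpha)+o(1)}$ words with $p_I=r^{\alpha+o(1)}$. Hence $\sum_{I\in\cW_r}p_I^q=r^{\tau(q)+o(1)}$. Now \eqref{eq:symb} gives $\tau_\mu=\tau$ on $[0,\infty)$. In case (ii), Theorem A gives $\tau_\mu(q)=\tau(q)$ at the given value of $q$.

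Let $F(\alpha')$ be the set of points of $X$ at which the lower local dimension of $\mu$ is at most $\alpha'$. The standard covering argument (see \cite{LN}) shows that
\[
\dim_HF(\alpha')\le q\alpha'-\tau_\mu(q)\qquad\text{for }q\ge0,
\]
and that $F(\alpha')$ is empty when the right side is negative. Let $\alpha$ be as in the theorem, and put $g=\tau^*(\alpha)$. In both cases we obtain $\dim_HE(\alpha)\le g$.

We also obtain that, for $\alpha'<\alpha$, the set $F(\alpha')$ is empty or has dimension less than $g$. In case (ii) this is immediate. In case (i), the function $\alpha'\mapsto\inf_{q\ge0}\{q\alpha'-\tau(q)\}$ is concave and non-decreasing, and it first reaches its maximum at $\tau'(0^+)$. So it is strictly increasing up to that point, wherever it is finite.

Take $\nu$ from Proposition \ref{prop:moran}. We claim that $\Pi\nu$ vanishes on all sets of Hausdorff dimension less than $g$. In case (i), Corollary \ref{cor:overlap} gives $\Pi\nu(B(x,r))\le r^{g-o(1)}$ for all $x$, and the claim follows.

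In case (ii), $\nu[I]\le r^{g-\alpha-o(1)}p_I$ for all $I\in\cW_r$. Thus $\Pi\nu(Q)\le r^{g-\alpha-o(1)}\mu(5Q)$ for every square $Q$ of the grid, and
\[
S_q(\Pi\nu,r)\le r^{q(g-\alpha)+\tau(q)-o(1)}=r^{(q-1)g-o(1)}.
\]
Since $q>1$, Markov's inequality and the Borel--Cantelli lemma show that $\Pi\nu$ has lower local dimension at least $g$ almost everywhere. This proves the claim.

It follows that $\Pi\nu$-almost no point lies in $\bigcup_{\alpha'<\alpha}F(\alpha')$. On the other hand, let $\omega\in\operatorname{supp}\nu$ and let $I\in\cW_r$ be its prefix. Then $\mu(B(\Pi\omega,2r))\ge p_I=r^{\alpha+o(1)}$. Therefore $\Pi\nu(E(\alpha))=1$, and $\dim_HE(\alpha)\ge g$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $v$ be a unit normal to $\ell$. The words with $l_I(v)\le r/2<l_{I^-}(v)$ cover $X\cap\ell$ by chords $f_I(B)\cap\ell$ of length at most $r$. They satisfy $l_I(v)\gtrsim r$, so Proposition \ref{prop:count} gives the first assertion.

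For the Assouad dimension, let $0<r<R\le1$. Let $D$ be a disc of radius $R$ that contains at least two points of $X$. We must cover $X\cap D$ by $O((R/r)^{1+t_0+\eps})$ discs of radius $r$. Let $I$ be the longest word with $X\cap D\subset f_I(X)$. By \eqref{eq:sep}, $\sigma_2(A_I)\lesssim R$. If $\sigma_2(A_I)\le r$, then $O(R/r)$ discs suffice.

Otherwise, $X\cap D$ is covered by the ellipses $f_K(B)$ that meet $D$, where $K=IJ$ and $\sigma_2(A_K)\le r<\sigma_2(A_{K^-})$. Group these words according to the power of two $L$ with
\[
L\le\min\{\sigma_1(A_K),R\}<2L.
\]
There are $O(1+\log(R/r))$ groups. In the group of $L$, each set $f_K(B)\cap D$ is covered by $O(L/r)$ discs of radius $r$, and each $f_K(B)$ contains a segment of length $L$ inside $2D$.

Take a square grid of mesh $L/2$ whose lines make an angle $\pi/4$ with the axes of $f_I(B)$. Each $f_K(B)$ in the group meets one of the $O(R/L)$ grid lines that cross $2D$. Let $\ell$ be such a line, with unit normal $v$. Then $l_I(v)\le\sqrt2\,\sigma_2(A_I)\lesssim R$ and $l_K(v)\ge\sigma_2(A_K)\gtrsim r$. Hence $l_J(v\cdot I)\gtrsim r/R$.

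Proposition \ref{prop:count}, applied to the line $f_I^{-1}(\ell)$, shows that there are $O((R/r)^{t_0+\eps/2})$ such words $J$. So each group needs at most
\[
O\Big(\frac RL\cdot\Big(\frac Rr\Big)^{t_0+\eps/2}\cdot\frac Lr\Big)
\]
discs. Summing over the groups gives $\dim_AX\le1+t_0=\max\{1,s_0\}$.

The last assertion follows because $\dim_HX=s_0$ for typical strongly separated systems \cite[Theorem 1.1]{BHR}, and $\dim_HX\le\dim_AX$.
\end{proof}

\end{document}
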